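\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Fr}{\operatorname{Frob}}

\begin{document}

\title{Curves over a fixed finite field with random matrix zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct curves of growing genus over a fixed finite field whose zeta zeros obey the GUE law.
This includes spacings, all correlations with no restriction on Fourier support, and ratios at distance $\asymp 1/g$ from the critical line.
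We also determine every local limit law that curves over such a field can have.
The results are unconditional for many fields, among them at least one of $\FF_7$, $\FF_8$, $\FF_{11}$, and hold for every finite field under GRH.
\end{abstract}

\maketitle

\section{Introduction}

Katz and Sarnak \cite{KS99a,KS99b} showed that the zeta zeros of most curves of genus $g$ over $\FF_q$ are spaced like eigenvalues of large random matrices, if first $q\to\infty$ and then $g\to\infty$.
The true analog of the Montgomery--Odlyzko law keeps $q$ fixed, and it is an old question whether random matrix statistics survive there \cite{KS99b,AIM}.
Two kinds of tools have been used:
\begin{itemize}
\item character sums, which give mesoscopic statistics \cite{FR10}, and local statistics for test functions of small Fourier support \cite{Rud10,ERR13};
\item homological stability \cite{BDPW,MPPRW}, from which Wang \cite{Wan24} obtains the Ratios Conjecture of \cite{CFZ08} at distance $q^{-\delta}$ from the critical line, and the one-level density for any given support, once $q$ is large in terms of the number of factors or the support.
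\end{itemize}
For any single $q$, both stop at a finite Fourier support.
Two problems left open in \cite{Wan24} are to remove the restrictions on $q$, and to reach distance $\asymp 1/g$ from the critical line.
(See \cite{GWX26} for uses of ratios at that distance.)
To our knowledge, even the existence question was open: no sequence of curves over one finite field was known to have GUE statistics.
In this paper we settle the existence question.

Curves are smooth, projective, and geometrically connected.
Put $e(x)=e^{2\pi ix}$.
For a curve $C/\FF_q$ of genus $g\ge1$, write the numerator of its zeta function as
\[
P_C(T)=\prod_{j=1}^{2g}\bigl(1-q^{1/2}e(-x_j/2g)\,T\bigr),
\qquad 0\le x_1\le\dots\le x_{2g}<2g,
\]
and let $L(s,C)=P_C(q^{-s})$.
Set $x_{j+2g}=x_j+2g$ for $j\in\ZZ$.
The multiset $X_C=\{x_j:j\in\ZZ\}$ lists the zeros of $L(s,C)$, scaled to mean spacing $1$.

For a prime $p$, let $\mathrm{GRH}(p)$ be the Riemann Hypothesis for the Dedekind zeta functions of all the fields $\QQ(\zeta_m,p^{1/n})$.
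Lemma~\ref{LEM:roots} defines a set $\cE$ of \emph{at most two} primes.
Call $q=p^\kappa$ \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(U)] $p\notin\cE$, the exponent $\kappa$ is odd, and $q-1$ has an odd prime factor;
\item[(G)] $\mathrm{GRH}(p)$ is true.
\end{itemize}
Thus infinitely many $q$, including at least one of $7,8,11$, are admissible unconditionally.
A proof of the Riemann Hypothesis for all Dedekind zeta functions has been announced in \cite{OAI26}, and would make every $q$ admissible.
We have not checked it and do not use it.

\begin{theorem}\label{THM:GUE}
Fix an admissible $q$.
There is a sequence of curves $C/\FF_q$, with $g\to\infty$, along which all of the following hold.
\begin{enumerate}
\item For every $n\ge2$ and $\phi\in C_c(\RR^{n-1})$, with the convention $u_1=0$,
\begin{multline*}
\frac1{2g}\sum_{\substack{j_1,\dots,j_n\in\ZZ\textnormal{ distinct}\\ 1\le j_1\le 2g}}
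\phi(x_{j_2}-x_{j_1},\dots,x_{j_n}-x_{j_1})\\
\to\int_{\RR^{n-1}}\phi(u_2,\dots,u_n)
\det\Bigl(\frac{\sin\pi(u_i-u_j)}{\pi(u_i-u_j)}\Bigr)_{i,j\le n}du_2\cdots du_n.
\end{multline*}
\item The distribution of the gaps $x_{j+1}-x_j$, for $1\le j\le 2g$, tends to the GUE spacing distribution.
\item For every $K\ge1$ and $a_i,b_i\in\CC$ with $\Re(b_i)\ne0$,
\begin{multline*}
\frac{\log q}{2\pi}\int_0^{2\pi/\log q}\prod_{i=1}^K
\frac{L(\frac12+it+a_i/\log q^{2g},C)}{L(\frac12+it+b_i/\log q^{2g},C)}\,dt\\
\to\lim_{N\to\infty}\int_{\mathrm U(N)}\prod_{i=1}^K\frac{\det(1-e^{-a_i/N}A)}{\det(1-e^{-b_i/N}A)}\,dA.
\end{multline*}
\end{enumerate}
\end{theorem}

Part (3) is the random matrix prediction for ratios in the $t$-aspect, at the microscopic scale, for all $K$ at once and with $q$ independent of $K$.
Since $\Re(b_i)$ may have either sign, the functional equation lets one include complex conjugate factors.

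The method gives a complete list of the possible local statistics.
Let $\mu_C$ be the law of the point process $X_C-t$, where $t$ is uniform in $[0,2g]$.

\begin{theorem}\label{THM:classify}
Fix an admissible $q$.
The law $\mu$ of a point process on $\RR$ (multiple points allowed) is a limit of laws $\mu_C$, for curves $C/\FF_q$ with $g\to\infty$, if and only if $\mu$ is invariant under translations and under $x\mapsto-x$, and has intensity at most $1$.
\end{theorem}

So Poisson, GOE, and GSE statistics occur too, as does the Alternative Hypothesis process of \cite{LR20}.
This contrasts with the macroscopic scale, where Tsfasman--Vl\u{a}du\c{t} \cite{TV97} and Serre \cite{Ser97} found strong constraints on the limiting density of zeros over a fixed field.

These are existence theorems, and the curves are special: they are quotients of Fermat curves, selected for their statistics.
We do not prove that a \emph{typical} curve over $\FF_q$ obeys the GUE law.
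The problems of \cite{Wan24}, which concern averages over all hyperelliptic curves, also remain open.

Here is the idea.
If a curve has multiplicatively independent Frobenius angles $\vartheta$, then extending the constant field by degree $d$ replaces $\vartheta$ by $d\vartheta$, and Kronecker's theorem produces any pattern we like.
We obtain the same effect by growing the genus while the field stays put.
For the curves
\[
y^r=u^k(u^k-b)^{q-1},
\]
with suitable $r$ and $k$, all the relevant Jacobi sums collapse to Gauss sums of order $r$.
An irreducible factor of $u^k-b$ of degree $d$ then contributes the pattern $d\vartheta$, repeated periodically.
We need one factor to dominate, which brings in Artin's primitive root conjecture.
The partial result of Gupta--Murty \cite{GM84} and Heath-Brown \cite{HB86} turns out to be enough, when combined with Baker's theorem.
The use of Frobenius orbits on characters to produce binomial factors of $L$-functions is familiar from constructions of large rank, such as Ulmer's \cite{Ulm07}.

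We isolate the arithmetic input as an axiom in \S\ref{SEC:framework}, deduce both theorems from it in \S\ref{SEC:analysis}, and verify it in \S\ref{SEC:curves}.

\section{General framework}\label{SEC:framework}

Let $\cX$ be the space of locally finite multisets in $\RR$, with the vague topology.
A \emph{law} is a Borel probability measure on $\cX$.
Laws carry the topology of weak convergence, which is metrizable.
A law is \emph{symmetric} if it is invariant under translations and under $x\mapsto-x$.
For periodic $X\in\cX$, let $\mu_X$ be the law of $X-t$ with $t$ uniform in a period.

For $D>0$, let $\cX_D$ be the compact set of $X\in\cX$ such that
\[
\bigl|\#(X\cap I)-|I|\bigr|\le D\qquad\text{for all bounded intervals }I.
\]
For an integer $N\ge1$, let $\cY_N\subseteq\cX_N$ be the compact set of $N$-periodic multisets with $N$ points per period.
A \emph{statistic} is a map $F$ from $\bigcup_D\cX_D$ to a Banach space whose restriction to each $\cX_D$ is continuous.
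By compactness,
\begin{equation}\label{EQN:statistic}
\int F\,d\mu_n\to\int F\,d\mu
\quad\text{if $\mu_n\to\mu$ and all these laws live on one $\cX_D$.}
\end{equation}

Let $\TT=\RR/\ZZ$.
For $M=2m$ and $y\in\TT^m$, define the multiset
\[
Y(y)=\bigsqcup_{i=1}^m\bigl(M(\ZZ+y_i)\sqcup M(\ZZ-y_i)\bigr)\in\cY_M.
\]
It depends continuously on $y$.
We consider the following property of a field $\FF_q$.
\begin{itemize}
\item \emph{Axiom P}(eriodic):
There are arbitrarily large $M=2m$ such that, for every $y\in\TT^m$, some sequence of curves $C/\FF_q$ with $g\to\infty$ has $X_C\in\cX_{2M}$ and $\mu_C\to\mu_{Y(y)}$.
\end{itemize}

\begin{theorem}\label{THM:axiom}
If $\FF_q$ satisfies Axiom P, then the conclusions of Theorems~\ref{THM:GUE} and~\ref{THM:classify} hold.
\end{theorem}

\section{General analysis}\label{SEC:analysis}

This section proves Theorem~\ref{THM:axiom}.
It involves no arithmetic.

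\begin{lemma}[Concatenation]\label{LEM:concat}
Let $\nu$ be a symmetric law on $\cY_N$.
For each $m\ge N$ there is $y^{(m)}\in\TT^m$ with $Y(y^{(m)})\in\cX_{4N}$, such that $\mu_{Y(y^{(m)})}\to\nu$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Take a sequence $Z_1,Z_2,\dots$ in $\cY_N$ that is equidistributed for $\nu$.
Let $h=\lfloor\sqrt{m/N}\rfloor$.
For $1\le i\le h$, fill the block $[(i-1)hN,ihN)$ with the points of $Z_i$ lying in it.
Fill $[h^2N,m)$ with the integers.
This places exactly $m$ points in $[0,m)$, which we call $My_1,\dots,My_m$.
For $0\le x\le m$, the number of them in $[0,x)$ is within $N$ of $x$.
Hence $Y(y)\in\cX_{4N}$.

Fix $R$, and let $t$ be uniform in $[-m,m)$.
With probability $1-O_{R,N}(1/h)$, the window $[t-R,t+R]$ lies inside one block or its mirror image.
So, after restricting configurations to $[-R,R]$, the law $\mu_{Y(y)}$ is within $o(1)$ in total variation of
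\[
\frac1{2h}\sum_{i\le h}(\mu_{Z_i}+\mu_{-Z_i}).
\]
This tends to $\frac12\int(\mu_Z+\mu_{-Z})\,d\nu(Z)$, which equals $\nu$ by symmetry.
\end{proof}

\begin{lemma}[Periodization]\label{LEM:period}
Every symmetric law $\mu$ of intensity at most $1$ is a limit of symmetric laws, each living on some $\cY_N$.
\end{lemma}

\begin{proof}
Let $W,n\ge1$ be integers, and let $N=nW$.
Fill the blocks $[(i-1)W,iW)$, for $1\le i\le n$, with independent samples of $\mu$ restricted to them.
If there are more than $N$ points, keep the leftmost $N$.
If there are fewer, add the missing ones at $0$.
Extend periodically, translate uniformly at random, and reflect with probability $\frac12$.
The result has a symmetric law on $\cY_N$.

Fix $\epsilon,R>0$.
A block has at most $W$ points on average.
By the law of large numbers, with probability tending to $1$ as $n\to\infty$, no point is removed from the first $(1-\epsilon)n$ blocks.
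So, outside an event of probability $O(R/W+\epsilon)+o(1)$, the window $[-R,R]$ shows a window of one unmodified sample.
Such a window has the law prescribed by $\mu$.
Let $n\to\infty$, then $W\to\infty$, and then $\epsilon\to0$.
\end{proof}

\begin{lemma}[Ratios are statistics]\label{LEM:ratio}
The limit
\[
\rho(X;z,w)=\lim_{R\to\infty}\prod_{x\in X:\,|x|\le R}\frac{z-x}{w-x}
\]
exists and is continuous on $\cX_D\times\CC\times(\CC\setminus\RR)$, for each $D$.
If $X\in\cY_N$ has points $x_1,\dots,x_N$ in one period, then
\begin{equation}\label{EQN:ratio}
\prod_{j=1}^N\frac{1-e((z-x_j)/N)}{1-e((w-x_j)/N)}=e\bigl(\tfrac{z-w}2\bigr)\,\rho(X;z,w).
\end{equation}
\end{lemma}

\begin{proof}
For $(z,w)$ in a compact set and $|x|$ large, the logarithm of the factor at $x$ is $(w-z)/x+O(x^{-2})$.
By partial summation, the sums of $1/x$ and of $1/x^2$ over $x\in X$ with $R<|x|\le R'$ are $O_D(1/R)$.
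So the convergence is uniform.
Each finite product is continuous at any $X$ not containing $\pm R$, which gives the continuity.
For \eqref{EQN:ratio}, write $1-e(u)=-2i\,e(u/2)\sin(\pi u)$ and use the product formula for the sine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:axiom}]
We first treat Theorem~\ref{THM:classify}.
Each $\mu_C$ is symmetric of intensity $1$.
The number of points in an open interval is lower semicontinuous on $\cX$, so any limit is symmetric of intensity at most $1$.
Conversely, the set of limits is closed.
By Axiom P it contains all $\mu_{Y(y)}$, for arbitrarily large $M$.
Lemmas~\ref{LEM:concat} and~\ref{LEM:period} then show that it contains every symmetric law of intensity at most $1$.

We turn to Theorem~\ref{THM:GUE}.
Fix $\omega\in C_c(\RR)$ with $\int\omega=1$, and label the points of $X$ in nondecreasing order.
For continuous compactly supported $\phi$, the sums
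\[
\sum_{j_1,\dots,j_n\text{ distinct}}\omega(x_{j_1})\phi(x_{j_2}-x_{j_1},\dots,x_{j_n}-x_{j_1}),
\qquad
\sum_j\omega(x_j)\phi(x_{j+1}-x_j)
\]
are statistics.
Their means under $\mu_C$ are the averages in (1) and (2).
Next, let $\Omega$ be a compact set of allowed shifts $(a_i,b_i)_{i\le K}$, and put $z_i=\sqrt{-1}\,a_i/2\pi$ and $w_i=\sqrt{-1}\,b_i/2\pi$.
By Lemma~\ref{LEM:ratio},
\[
X\mapsto\prod_{i\le K}e\bigl(\tfrac{z_i-w_i}2\bigr)\rho(X;z_i,w_i)
\]
is a statistic with values in $C(\Omega)$.
Its mean under $\mu_C$ is the left side of (3).
Let $\phi$ run over a countable dense family for each $n$, and let $\Omega$ run over a countable exhaustion for each $K$.
List the resulting statistics as $F_1,F_2,\dots$.

Let $\nu_N$ be the symmetric law on $\cY_N$ given by the rescaled eigenangles of a Haar-random element of $\mathrm U(N)$.
By Lemma~\ref{LEM:concat} and \eqref{EQN:statistic} on $\cX_{4N}$, we can choose $M$ as in Axiom P, and $y\in\TT^{M/2}$, such that the means of $F_1,\dots,F_N$ under $\mu_{Y(y)}$ are within $1/N$ of their means under $\nu_N$.
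By Axiom P and \eqref{EQN:statistic} on $\cX_{2M}$, some curve $C_N$ of genus $>N$ then satisfies
\[
\Bigl\|\int F_i\,d\mu_{C_N}-\int F_i\,d\nu_N\Bigr\|<\frac2N\qquad(i\le N).
\]
As $N\to\infty$, the correlations and spacings of $\nu_N$ tend to the GUE limits \cite{KS99a}.
The limit on the right side of (3) exists by \cite{BG06,CNN17}.
This proves (3), and proves (1) and (2) for a dense family of $\phi$.
The measures in (1) and (2) are positive, so the convergence extends to all $\phi$.
\end{proof}

\section{Two families of curves}\label{SEC:curves}

By Theorem~\ref{THM:axiom}, it remains to verify Axiom P for admissible $q=p^\kappa$.

\subsection{Gauss sums}

For a nontrivial character $\lambda$ of $\FF_Q^\times$, where $Q$ is a power of $p$, let $\tau(\lambda)=\sum_x\lambda(x)e(\operatorname{Tr}_{\FF_Q/\FF_p}(x)/p)$.
We use the standard facts \cite{BEW98}
\begin{equation}\label{EQN:gauss}
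\tau(\lambda^p)=\tau(\lambda),\qquad
\tau(\lambda)\tau(\lambda^{-1})=\lambda(-1)Q,\qquad
J(\lambda,\lambda')=\frac{\tau(\lambda)\tau(\lambda')}{\tau(\lambda\lambda')},
\end{equation}
where $J(\lambda,\lambda')=\sum_w\lambda(w)\lambda'(1-w)$ and $\lambda\lambda'\ne1$.

\begin{lemma}[Choice of $r$]\label{LEM:r}
Let $V=8p\kappa(q-1)$.
There are primes $r\equiv-1\pmod V$ such that the order $f$ of $p$ modulo $r$ is prime to $V$, and $M=(r-1)/f$ is arbitrarily large.
\end{lemma}

\begin{proof}
Let $t\nmid V$ be a large prime.
The maximal abelian subfield of $K_t=\QQ(\zeta_t,p^{1/t})$ is $\QQ(\zeta_t)$, so $K_t$ is linearly disjoint from $\QQ(\zeta_V)$.
By Chebotarev's theorem, some prime $r\equiv-1\pmod V$ splits completely in $K_t$.
Then $t\mid r-1$ and $p$ is a $t$th power modulo $r$, so $t\mid M$.
Since $r\equiv-1\pmod{8p}$, quadratic reciprocity shows that $p$ is a square modulo $r$.
Thus $f$ divides $(r-1)/2$, which is prime to $V$.
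\end{proof}

Fix such an $r$ from now on.
Then $r>q$, the order $f$ is odd and greater than $1$, and $p$ and $q$ generate the same subgroup of $(\ZZ/r)^\times$.
The quotient $G=(\ZZ/r)^\times/\langle q\rangle$ has even order $M=2m$, and $-1\ne1$ in $G$.
Every character of order $r$ on an extension of $\FF_q$ is trivial on $\FF_q^\times$.

Fix a character $\chi_0$ of $\FF_{q^f}^\times$ of order $r$.
For $a\in G$, put
\[
\alpha_a=-\tau(\chi_0^a)=q^{f/2}e(\vartheta_a).
\]
By \eqref{EQN:gauss} this is well defined, and $\vartheta_{-a}=-\vartheta_a$.
Since $\chi_0$ is trivial on $\FF_p^\times$, we have $\alpha_a\in\QQ(\zeta_r)$.
The automorphism $\sigma_t\colon\zeta_r\mapsto\zeta_r^t$ sends $\alpha_a$ to $\alpha_{ta}$.
By the Davenport--Hasse lifting theorem, the character $\chi_0^a\circ\operatorname{Norm}$ of $\FF_{q^{fn}}^\times$ has Gauss sum $-\alpha_a^n$.
Let $\vartheta\in\TT^m$ list the $\vartheta_a$ over a set of representatives for $G/\{\pm1\}$.

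The qualitative part of the next lemma is classical; cf.~\cite{Yam66}.

\begin{lemma}[Independence]\label{LEM:indep}
There are $c,B>0$ such that $\|h\cdot\vartheta\|\ge c|h|^{-B}$ for all nonzero $h\in\ZZ^m$.
In particular, $h\cdot\vartheta$ is irrational.
\end{lemma}

\begin{proof}
Suppose $h\cdot\vartheta=0$ in $\TT$.
Extend $h$ to an odd function on $G$.
Then $\prod_{a\in G}\alpha_a^{h_a}=1$, and by applying $\sigma_t$ we get $\prod_a\alpha_{ta}^{h_a}=1$ for all $t\in G$.
By Stickelberger's theorem \cite[Chapter~11]{BEW98}, for a suitable valuation above $p$, the valuation of $\alpha_a$ is
\[
v(a)=\sum_{i=0}^{\kappa f-1}\Bigl\{\frac{ap^i}r\Bigr\}.
\]
So $\sum_ah_av(ta)=0$ for all $t$.
For an odd character $\psi$ of $G$, we have
\[
\sum_{a\in G}v(a)\psi(a)=\frac\kappa r\sum_{x=1}^{r-1}x\psi(x)\ne0,
\]
because $L(0,\psi)\ne0$.
Hence the Fourier transform of $h$ vanishes at all odd characters, and $h=0$.

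The numbers $e(\vartheta_a)$ are algebraic.
So Baker's theorem \cite[Theorem~3.1]{Bak75} bounds every nonzero linear form in their logarithms and $2\pi i$, with integer coefficients of size at most $H\ge2$, from below by $H^{-O(1)}$.
This gives the inequality.
\end{proof}

\subsection{Proof of Axiom P under (U)}

Fix an odd prime $\ell_0\mid q-1$ and a generator $b$ of $\FF_q^\times$.

\begin{proposition}[The binomial family]\label{PROP:binomial}
Let $\ell>r$ be a prime such that $q$ is a primitive root modulo $\ell$ and $\gcd(\ell-1,f\ell_0)=1$.
Let $j\ge0$, and put
\[
d_0=\ell_0^j,\qquad d_1=d_0(\ell-1),\qquad k=d_0\ell.
\]
Let $C$ be the smooth projective model of $y^r=u^k(u^k-b)^{q-1}$.
Then $2g=(r-1)k$, and
\begin{equation}\label{EQN:binomial}
P_C(T)=\prod_{a\in G}\bigl(1-\alpha_a^{d_0}T^{fd_0}\bigr)\bigl(1-\alpha_a^{d_1}T^{fd_1}\bigr).
\end{equation}
Consequently,
\begin{equation}\label{EQN:zeros}
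X_C=\tfrac\ell{\ell-1}\,Y(d_1\vartheta)\ \sqcup\ \ell\,Y(d_0\vartheta).
\end{equation}
\end{proposition}

\begin{proof}
The integer $k$ is prime to $pr$.
The right side of the equation has order $k$ at $0$, order $q-1$ at the $k$ roots of $u^k-b$, and order $-kq$ at $\infty$.
None of these is divisible by $r$.
So the cover is totally ramified at these $k+2$ points, and $2g=(r-1)k$.

Next we factor $u^k-b$.
Write $b=b_0^\ell$, where $b_0$ also generates $\FF_q^\times$.
The binomial $u^{d_0}-b_0$ is irreducible \cite[Theorem~3.75]{LN97}; let $\beta$ run over its roots.
The roots of $u^k-b$ are the products $\zeta\beta$ with $\zeta^\ell=1$.
The field $\FF_q(\zeta\beta)$ contains $\zeta^{d_0}$, and hence contains $\zeta$ and $\beta$.
For $\zeta\ne1$ it therefore has degree $\operatorname{lcm}(d_0,\ell-1)=d_1$.
Thus $u^k-b$ has exactly two irreducible factors, of degrees $d_0$ and $d_1$.

Let $Q=q^n$.
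We have
\[
\#C(\FF_Q)=Q+1+\sum_\chi S(\chi),\qquad
S(\chi)=\sum_{u\in\FF_Q}\chi\bigl(u^k(u^k-b)^{q-1}\bigr),
\]
where $\chi$ runs over the characters of $\FF_Q^\times$ of order $r$.
Such characters exist only if $f\mid n$.
Put $u^k=bw$, and detect $k$th powers with characters $\eta$.
Since $\chi$ is trivial on $\FF_q^\times$, we get
\[
S(\chi)=\sum_{\eta^k=1}\eta(b)\,J(\eta\chi,\chi^{q-1})
=\tau(\chi^{q-1})\sum_{\eta^k=1}\eta(b)\frac{\tau(\eta\chi)}{\tau(\eta\chi^q)}.
\]
Now $q^{d_1}\equiv1\pmod k$, and $\gcd(d_1,f)=1$.
So some power $P$ of $q$ satisfies $P\equiv1\pmod k$ and $P\equiv q\pmod r$.
Then $\eta\chi^q=(\eta\chi)^P$, and by \eqref{EQN:gauss} every quotient above equals $1$.
Therefore
\[
S(\chi)=\tau(\chi^{q-1})\cdot\#\{u\in\FF_Q:u^k=b\}.
\]
The map $\chi\mapsto\chi^{q-1}$ permutes the characters of order $r$.
Summing over $\chi$, we obtain
\[
q^n+1-\#C(\FF_{q^n})=\sum_{d\in\{d_0,d_1\}}\ \sum_{a\in G}fd\,\mathbf 1_{fd\mid n}\,\alpha_a^{n/f}.
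\]
The summand is the sum of the $n$th powers of the roots of $z^{fd}=\alpha_a^d$.
This proves \eqref{EQN:binomial}.
Since $2g=fMk$, the factor indexed by $(d,a)$ contributes $(k/d)M(\ZZ-d\vartheta_a)$ to $X_C$.
This proves \eqref{EQN:zeros}.
\end{proof}

We need a good supply of primes $\ell$.
The next lemma is what the argument of \cite{HB86} gives.
We include the deduction because we need control of $\ell-1$.

\begin{lemma}[Primitive roots]\label{LEM:roots}
For a prime $p$, let $\cL_p$ be the set of primes $\ell\equiv5\pmod 8$ such that $p$ is a primitive root modulo $\ell$, and all prime factors of $(\ell-1)/4$ exceed $\ell^{1/5}$.
Let $\cE$ be the set of $p$ for which $\#(\cL_p\cap[1,x])=o(x/\log^2x)$.
Then $\#\cE\le2$.
\end{lemma}

\begin{proof}
We use \cite[Lemma~1]{HB86} in the following form.
Let $u,v$ be coprime, with $16\mid v$, $4\mid u-1$, and $\gcd(\frac{u-1}4,v)=1$.
Then there are $\gamma>\frac14$ and $\delta>0$ such that, for $\gg x/\log^2x$ primes $\ell\le x$ with $\ell\equiv u\pmod v$, the number $n=(\ell-1)/4$ is either a prime, or a product $t_1t_2$ of primes with $n^\gamma\le t_1\le n^{1/2-\delta}$.

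Suppose $p_1,p_2,p_3\in\cE$ are distinct.
Take $v=16p_1p_2p_3$.
Take $u\equiv5\pmod{16}$ to be a quadratic nonresidue modulo each odd $p_i$.
For the resulting primes $\ell$, each $p_i$ is a nonresidue modulo $\ell$, so its order is divisible by $4$.

Only $O(y^2)$ primes divide $\prod_{n\le y}(p_i^n-1)$.
So we may discard the $o(x/\log^2x)$ primes $\ell$ for which some $p_i$ has order $4$ or $4t_1$.
If no $p_i$ is a primitive root for a remaining $\ell$, then all three lie in the subgroup of order $4t_2\le y$, where $y=4x^{1-\gamma}$.
By the pigeonhole principle, $\ell$ divides the numerator of a nonzero number $p_1^{n_1}p_2^{n_2}p_3^{n_3}-1$ with $|n_i|\le y^{1/3}$.
This happens for $O(y^{4/3})=o(x/\log^2x)$ primes.
Hence $\gg x/\log^2x$ primes $\ell\le x$ lie in $\bigcup_i\cL_{p_i}$, a contradiction.
\end{proof}

We know nothing about the distribution of $\ell\vartheta$ for $\ell\in\cL_p$.
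The factor $\ell_0^j$ makes up for this.
The following lemma is a simple relative of the entropy arguments in \cite{BLMV09}.

\begin{lemma}[Dilation]\label{LEM:dilate}
Let $S$ be a set of positive integers for which $\#(S\cap[1,x])$ is not $o(x/\log^2x)$.
Then $\{\ell_0^jn\vartheta:j\ge0,\ n\in S\}$ is dense in $\TT^m$.
\end{lemma}

\begin{proof}
Suppose not.
Then the set misses some half-open $\ell_0$-adic cube $U$, of side $\ell_0^{-i}$ say, with $i\ge1$.
Let $E_A$ be the set of $y\in\TT^m$ with $\ell_0^{ij}y\notin U$ for $0\le j<A$.
These conditions involve disjoint blocks of digits.
So $E_A$ has volume $(1-\ell_0^{-im})^A$, and is a union of at most $\ell_0^{imA}$ cubes.
Choose $A\asymp\log\log x$ so that the volume is at most $(\log x)^{-3}$.
The number of cubes is then $(\log x)^{O(1)}$.

By Lemma~\ref{LEM:indep} and the Erd\H{o}s--Tur\'an--Koksma inequality, the points $n\vartheta$ with $n\le x$ have discrepancy $O(x^{-c'})$ for some $c'>0$.
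Since $n\vartheta\in E_A$ for all $n\in S$, we get
\[
\#(S\cap[1,x])\ll x(\log x)^{-3}+x^{1-c'}(\log x)^{O(1)},
\]
a contradiction.
\end{proof}

We can now verify Axiom P under (U), for the value of $M$ attached to $r$.
Let $y\in\TT^m$.
Apply Lemma~\ref{LEM:dilate} to the sets $\{\ell-1:\ell\in\cL_p,\ \ell>n\}$ for $n=1,2,\dots$.
This gives a sequence of pairs $(\ell,j)$ with $\ell\in\cL_p$, $\ell\to\infty$, and $\ell_0^j(\ell-1)\vartheta\to y$.
The integer $\kappa f\ell_0$ is odd, so it is prime to $\ell-1$ for large $\ell$.
In particular $q$ is a primitive root modulo $\ell$, and Proposition~\ref{PROP:binomial} applies.

The two pieces of \eqref{EQN:zeros} are periodic with $M$ points per period, and their densities add up to $1$.
Hence $X_C\in\cX_{2M}$.
The second piece has density $1/\ell$, so it meets a random window of fixed length with probability $O(1/\ell)$.
The first piece has $d_1\vartheta\to y$, and its dilation factor tends to $1$.
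Therefore $\mu_C\to\mu_{Y(y)}$, as required.

\subsection{Proof of Axiom P under (G)}

Here $q$ is arbitrary, and we use a dihedral variant.
Let $D_\ell\in\ZZ[x]$ be the Dickson polynomial, defined by $D_\ell(u+u^{-1})=u^\ell+u^{-\ell}$.

\begin{proposition}[The Dickson family]\label{PROP:dickson}
Let $\ell>r$ be a prime with $\ell\equiv q\pmod r$, and put $d=(\ell-1)/2$.
Assume that $\gcd(d,f)=1$ and that $q$ generates $(\ZZ/\ell)^\times/\{\pm1\}$.
Let $C$ be the smooth projective model of $y^r=D_\ell(x)-2$.
Then $2g=(r-1)d$, and for some sign $\varepsilon=\pm1$ we have
\[
P_C(T)=\prod_{a\in G}\bigl(1-\varepsilon\alpha_a^dT^{fd}\bigr).
\]
Consequently, $X_C$ is a translate of $Y(d\vartheta)$.
\end{proposition}

\begin{proof}
We have $D_\ell(x)-2=\prod_{\zeta^\ell=1}(x-\zeta-\zeta^{-1})$.
This has one simple root and $d$ double roots, and $r\nmid\ell$.
So $2g=(r-1)d$.
For $\chi=\chi_0^a$, the $\chi$-part $H_\chi$ of $H^1(C_{\overline{\FF}_q})$ has dimension $d$.
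Let $\Lambda_\chi(T)=\det(1-T\Fr_{q^f}\mid H_\chi)$.
This is the $L$-function of the character sums $\sum_x\chi(D_\ell(x)-2)$ over $\FF_{q^f}$ and its extensions.
Hence
\begin{equation}\label{EQN:equivariance}
\Lambda_\chi\in\QQ(\zeta_r)[T],\qquad
\sigma_t\Lambda_\chi=\Lambda_{\chi^t},\qquad
\Lambda_{\chi^q}=\Lambda_\chi,\qquad
P_C(T)=\prod_{a\in G}\Lambda_{\chi_0^a}(T^f).
\end{equation}

The curve $C$ is the quotient of $\widetilde C\colon y^r=u^{-\ell}(u^\ell-1)^2$ by $u\mapsto u^{-1}$.
In turn, $\widetilde C$ is a $(\mu_r\times\mu_\ell)$-cover of the line $w=u^\ell$, branched over $0,1,\infty$.
As usual \cite{Wei49}, its $H^1$ is a sum of lines indexed by the characters $(\chi,\eta)$ with $\chi\ne1$.
For $Q=q^{2fd}$, the element $\Fr_Q$ acts on such a line by $-J(\chi^{-1}\eta,\chi^2)$, with the characters now viewed on $\FF_Q^\times$.
The involution exchanges $\eta$ and $\eta^{-1}$.
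So each of the $d$ pairs $\{\eta,\eta^{-1}\}$ with $\eta\ne1$ gives a line in $H_\chi$, and these lines span $H_\chi$.
They are permuted cyclically by $\Fr_{q^f}$, since $q^f$ generates $(\ZZ/\ell)^\times/\{\pm1\}$.
It follows that $\Lambda_\chi(T)=1-\beta_aT^d$, where
\[
\beta_a^2=-J(\chi^{-1}\eta,\chi^2)=\alpha_{2a}^{2d}\,R,
\qquad
R=\frac{\tau(\chi^{-1}\eta)}{\tau(\chi\eta)},
\]
for every $\eta\ne1$.
In particular $R$ does not depend on $\eta$.

The Davenport--Hasse product formula \cite[Chapter~11]{BEW98} states that
\[
\prod_{\eta^\ell=1}\tau(\chi\eta)=\chi^{-\ell}(\ell)\,\tau(\chi^\ell)\prod_{\eta^\ell=1,\ \eta\ne1}\tau(\eta).
\]
Here $\chi(\ell)=1$ and $\tau(\chi^\ell)=\tau(\chi^q)=\tau(\chi)$.
So $\prod_{\eta\ne1}\tau(\chi\eta)$ is independent of $\chi$.
Comparing $\chi$ with $\chi^{-1}$ gives $R^{\ell-1}=1$.

Thus $\beta_a/\alpha_{2a}^d$ is a root of unity.
By \eqref{EQN:equivariance}, it lies in the subfield of $\QQ(\zeta_r)$ fixed by $\sigma_q$.
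This subfield is proper, so its only roots of unity are $\pm1$.
The sign is independent of $a$, because the $\sigma_t$ permute these quotients transitively.
This gives the formula for $P_C$.
The last assertion follows as in Proposition~\ref{PROP:binomial}, with a translation by $M/2$ if $\varepsilon=-1$.
\end{proof}

\begin{lemma}[Equidistribution]\label{LEM:equi}
Assume $\mathrm{GRH}(p)$.
Let $\cL$ be the set of primes $\ell$ with $\ell\equiv-1\pmod{4f\kappa}$ and $\ell\equiv q\pmod r$ that do not split completely in $K_t=\QQ(\zeta_t,p^{1/t})$ for any odd prime $t$.
Then $\cL$ is infinite, and the points $\frac{\ell-1}2\vartheta$, for $\ell\in\cL$, are equidistributed in $\TT^m$.
\end{lemma}

\begin{proof}
The congruences define a reduced residue class modulo $v=4f\kappa r$.
Let $\cL_z\supseteq\cL$ be defined in the same way, but using only $t\le z$.
If $t\mid v$, then no prime in the class is $1$ modulo $t$.
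If $t\nmid v$, then $K_t$ is linearly disjoint from $\QQ(\zeta_v)$, so a proportion $1/(t(t-1))$ of the primes in the class split completely in $K_t$.
These proportions sum to less than $\frac12$.
So $\cL_z$ has density at least $1/(2\varphi(v))$ among the primes.
By Hooley's estimates \cite{Hoo67}, under $\mathrm{GRH}(p)$ the set $\cL_z\setminus\cL$ has upper density $O(1/z)$.

Hence $\cL$ has positive lower density.
By Weyl's criterion and Lemma~\ref{LEM:indep}, it suffices to show, for fixed $z$ and irrational $\xi$, that
\begin{equation}\label{EQN:weyl}
\sum_{\ell\le x,\ \ell\in\cL_z}e(\xi\ell)\log\ell=o(x).
\end{equation}
Choose a reduced fraction $h/n$ with $n\le x^{2/3}$ and $|\xi-h/n|\le1/(nx^{2/3})$.
Then $n\to\infty$ with $x$.

The set $\cL_z$ is defined by Frobenius classes in a fixed field $E$ of the form $\QQ(\zeta_{vw},p^{1/w})$.
By Artin induction, its indicator is a linear combination of characters induced from cyclic subgroups.
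Their twists by a Dirichlet character $\psi$ modulo $n$ have Hecke $L$-functions that are factors of the zeta function of $E(\zeta_n)$.
So $\mathrm{GRH}(p)$ gives, for $y\le x$,
\[
\sum_{\ell\le y,\ \ell\in\cL_z}\psi(\ell)\log\ell=c_\psi y+O_z(x^{1/2}\log^2x),
\]
where $|c_\psi|\le1$, and $c_\psi=0$ for all but $O_z(1)$ characters $\psi$.
Expand $e(h\ell/n)$ in the characters $\psi$; the coefficients have size at most $n^{1/2}/\varphi(n)$.
Partial summation then bounds the left side of \eqref{EQN:weyl} by
\[
\ll_z\frac{xn^{1/2}}{\varphi(n)}+n^{1/2}x^{1/2}\Bigl(1+\frac{x^{1/3}}n\Bigr)\log^2x=o(x).\qedhere
\]
\end{proof}

Let $\ell\in\cL$ be large, and let $d=(\ell-1)/2$.
Then $d$ is odd and prime to $f\kappa$, and $p$ is not a $t$th power modulo $\ell$ for any prime $t\mid d$.
So $p$, and hence $q$, generates the cyclic group $(\ZZ/\ell)^\times/\{\pm1\}$ of order $d$.
Proposition~\ref{PROP:dickson} gives $X_C\in\cY_M$ and $\mu_C=\mu_{Y(d\vartheta)}$.
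By Lemma~\ref{LEM:equi}, we can make $d\vartheta$ tend to any $y\in\TT^m$ as $\ell\to\infty$.
This verifies Axiom P under (G).

Since $M$ can be arbitrarily large by Lemma~\ref{LEM:r}, Theorems~\ref{THM:GUE} and~\ref{THM:classify} follow.

\appendix

\section{Discussion of the construction}

Primitive roots enter for a concrete reason.
If $u^k-b$ had two large irreducible factors of the same degree, the proof of Proposition~\ref{PROP:binomial} would give the same zeros twice.
No choice of the multiplier could then produce level repulsion.

The GUE members of our families are rare.
By Lemma~\ref{LEM:equi}, under $\mathrm{GRH}(p)$ a typical curve in the Dickson family looks like $Y(y)$ for a uniformly random $y$, which is close to a Poisson process when $M$ is large.
Thus the construction gives no evidence about typical curves.
Theorem~\ref{THM:classify} does show that any proof of the GUE law for typical curves over an admissible field must use the averaging: an individual curve obeys no local constraint beyond the obvious ones.

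The degree $r$ of our covers must tend to infinity, since it governs the number $m$ of free angles.
It may do so arbitrarily slowly in terms of the genus.
We do not know whether the curves in Theorem~\ref{THM:GUE} can be taken hyperelliptic.
That would give quadratic Dirichlet $L$-functions over a fixed $\FF_q(t)$ with GUE zeros, and seems the natural next step toward the problems of \cite{Wan24}.

\end{document}
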